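\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\de}{\partial}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Projan}{\operatorname{Projan}}
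\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title[Hitchin deformations and global Torelli]{Completeness of Hitchin deformations and a global Torelli theorem for log symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider projective Poisson manifolds having a log canonical anticanonical divisor with Poisson components. We prove that if an ample class survives Hitchin's deformation in its own direction to first order, then this deformation exists for every complex value of the parameter and the class stays ample. As an application we prove, in every dimension, the global Torelli theorem and the surjectivity of the period map for projective log symplectic manifolds with log canonical polar divisor, $h^{0,1}=h^{0,2}=0$ and fixed residue.
\end{abstract}

\maketitle

\section*{Introduction}

Nigel Hitchin discovered in \cite{hitchin} that, on a compact K\"ahler manifold $X$ with a holomorphic Poisson structure $\pi$, every class $\pi^{\#}(\omega)\in H^1(X,\Theta_X)$ with $\omega\in H^{1,1}(X)$ is tangent to a deformation of $(X,\pi)$. Fiorenza and Manetti \cite{FM} explained and extended this result by means of the formality of the Koszul bracket, and Gualtieri \cite{gualtieri} gave a further proof through Dirac geometry.

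When $\pi$ is symplectic and $\omega$ is K\"ahler, Hitchin's deformation is the germ of a twistor family. Twistor families are useful because they are global: the surjectivity of the period map and the global Torelli theorem for hyperk\"ahler manifolds rest on this \cite{verbitsky,huybrechts}. When $\pi$ degenerates there is no compact hyperk\"ahler metric to work with, and the above constructions only give small deformations. Accordingly, for log symplectic manifolds there are local Torelli theorems \cite{ran,MPS}, while the global theorems we know of concern surfaces \cite{looijenga,GHK,friedman}. For log Calabi-Yau pairs of higher dimension a Torelli theorem is expected, and Lutz \cite{lutz} has proved a generic one for a class of threefolds.

In this paper we construct the global families. Let $(X,\pi)$ be a projective Poisson manifold with a \emph{Poisson boundary}: an effective $\Q$-divisor $\Delta$ with Poisson components such that $(X,\Delta)$ is log canonical and $K_X+\Delta\sim_{\Q}0$. Let $L$ be ample. For $L$ to survive the deformation $\pi^{\#}(c_1(L))$ to first order, $\pi$ must pair to zero with every holomorphic $2$-form. We show that this condition is also sufficient globally (Theorem~\ref{thm.complete}): \emph{there is a smooth projective family of Poisson manifolds $X_t$, $t\in\C$, with $X_0=X$, on which $L$ extends to an ample class $L_t$, and whose Kodaira-Spencer class at every $t$ is $\pi_t^{\#}(c_1(L_t))$.}

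These families can play the role of twistor lines. Let $X$ be a projective log symplectic manifold with form $\sigma$ and log canonical polar divisor $D$, and assume $H^1(X,\Oh_X)=H^2(X,\Oh_X)=0$. Consider the locally trivial deformations in which the period $[\sigma]\in H^2(X\setminus D,\C)$ moves only by classes coming from $X$. We prove (Theorem~\ref{thm.torelli}) that \emph{every such period occurs, that the period determines the manifold up to a birational symplectic map, and that together with an ample class it determines the manifold up to isomorphism.} This applies for instance to the Hilbert schemes studied by Hitchin. It also yields a Torelli theorem for log symplectic normal crossing pairs (Corollary~\ref{cor.pairs}), which extends to all even dimensions the Torelli theorem for deformation equivalent Looijenga pairs.

The proof uses no estimates. Hitchin deformations can be pulled back along proper Poisson maps, and the one attached to the canonical class is trivial. We may therefore replace $L$ by $L+sK_X$ and follow the minimal model program until the Poisson structure becomes zero, where there is nothing to prove. The difficulty is to go back through the flips, and this is where the boundary is used. We do not know whether the theorem holds without a Poisson boundary, and we say nothing about deformations that change the residue of $\sigma$.

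\subsection*{Glossary and background}

For singularities of pairs and the minimal model program we refer to \cite{KM,BCHM}. We use the following conventions.
\begin{itemize}
\item A normal variety $Y$ is of \emph{klt type} if $(Y,B)$ is klt for some effective $\Q$-divisor $B$. It then has rational singularities.
\item A \emph{contraction} is a projective map $f\colon X\to Y$ with $f_*\Oh_X=\Oh_Y$.
\item Line bundles and $\Q$-line bundles are written additively. The class $c_1(L)$ is that of the cocycle $d\log g_{ij}$, not divided by $2\pi i$.
\item $T$ is a connected and simply connected open subset of $\C$ containing $0$, with coordinate $t$. The fibres of $\sX\to T$ are denoted by $X_t$.
\end{itemize}

\bigskip
\section{Review of Poisson line bundles}

A \emph{Poisson space} is a reduced complex space with a Poisson bracket on its structure sheaf. We write $H_g=\{g,-\}$ and call $g$ a \emph{Casimir} if $H_g=0$. A subvariety is \emph{Poisson} if every $H_g$ is tangent to it; it then inherits a bracket. On a normal space, brackets and vector fields extend across subsets of codimension two, so a bracket amounts to a Poisson bivector $\pi$ on the smooth locus. In particular a bracket lifts to every small modification. It also descends along every contraction.

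\begin{definition}[see \cite{polishchuk}]
A \emph{Poisson line bundle} is a line bundle together with a Poisson vector field $Z_e$ for every local frame $e$, compatibly with restrictions, such that $Z_{ue}=Z_e+H_{\log u}$ for every unit $u$.
\end{definition}

Setting $Z_{e\otimes e'}=Z_e+Z_{e'}$ we may add Poisson line bundles and speak of Poisson $\Q$-line bundles.

\begin{example}\label{ex.canonical}
On a normal Poisson space with $\Q$-Cartier canonical class, $K$ is a Poisson $\Q$-line bundle. For a frame $e$ of $mK$ take the modular vector field, defined on the smooth locus by $Z_e(g)=-(\operatorname{Lie}_{H_g}e)/e$. It kills every Casimir.
\end{example}

\begin{definition}\label{def.family}
A \emph{Hitchin family} $(\sX,\sL)$ over $T$ consists of a Poisson space $\sX$, a proper map $p\colon\sX\to T$ such that $t$ is a Casimir, and a Poisson $\Q$-line bundle $\sL$ with $Z_e(t)=1$ for every frame $e$. It is \emph{polarized} if $\sL$ is $p$-ample.

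A \emph{morphism} $F\colon(\sX,\sL)\to(\sY,\sA)$ is a Poisson map over $T$, with an identification $\sL=F^*\sA$, such that $Z_{F^*e}$ is $F$-related to $Z_e$ for every frame $e$ of $\sA$.
\end{definition}

Over a formal disc these are Kaledin's moment systems, also known as twistor deformations \cite{kaledin,namikawa}.

The flow of $Z_e$ shows that $\sX$ is covered by \emph{flow boxes}. These are open sets isomorphic to $V\times T'$, with $V$ open in a fibre and $T'$ a disc, on which $Z_e=\de/\de t$ and the bracket does not depend on $t$. Hence $p$ is flat. Since $p$ is proper and $T$ is connected, every germ of a fibre is isomorphic to a germ of $X_0$; for example, all fibres are smooth if $X_0$ is. For the same reason, a closed subset that is a product in suitable flow boxes, and misses one fibre, is empty.

If the frames $e_i$ have transition functions $g_{ij}$, the Kodaira-Spencer cocycle of the family is
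\begin{equation}\label{equ.KS}
Z_{e_j}-Z_{e_i}=H_{\log g_{ij}}=\pi^{\#}(d\log g_{ij}).
\end{equation}
Thus a Hitchin family is tangent to Hitchin's class $\pi_t^{\#}(c_1(L_t))$ at every $t$.

We put $R(\sL)=\bigoplus_m p_*\Oh(m\sL)$, where $m\ge0$ runs over the multiples of a sufficiently divisible integer.

\begin{lemma}\label{lem.proj}
Let $(\sX,\sL)$ be a Hitchin family with normal connected fibres. Assume that $R(\sL)$ is locally finitely generated and nonzero in some positive degree. Then $\sY=\Projan R(\sL)$, with $\sA=\Oh(1)$, is a polarized Hitchin family. Where a section $v$ of $m\sL$ does not vanish, the natural map $\sX\dashrightarrow\sY$ is Poisson and relates the two vector fields $Z_v$. In particular it is a morphism of Hitchin families if $\sL$ is $p$-semiample.
\end{lemma}

\begin{proof}
The formula
\[\{ae^m,be^n\}=\bigl(\{a,b\}+m\,aZ_e(b)-n\,bZ_e(a)\bigr)e^{m+n}\]
does not depend on the frame and makes $R=R(\sL)$ a graded Poisson algebra. For $v$ of degree $m>0$ we have $\{v,t\}=mv$. The degree zero part of $R[1/v]$ is closed under the bracket and has $t$ as a Casimir, and $Z_v=\{v,-\}/v$ is a Poisson derivation of it. This defines the structure on $\sY$, locally over $T$, and proves the assertions on the natural map.

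It remains to find one multiple of $\sA$ that is a line bundle over all of $T$. Choose $m$ such that, along one fibre, $\Oh(m)$ is invertible and $\Oh(m)^{\otimes k}=\Oh(km)$ for all $k$. The derivation $\{v,-\}/v$ acts on every graded piece of $R[1/v]$, so the loci where these properties fail are products in flow boxes. They are therefore empty.
\end{proof}

\bigskip
\section{Transport along a Hitchin family}

\begin{proposition}\label{prop.transport}
Let $(\sY,\sA)$ be a Hitchin family over $T$ and $f\colon X\to Y_0$ a proper Poisson map. Then $f$ is the central fibre of a morphism of Hitchin families $F\colon\sX\to\sY$, unique up to a unique isomorphism over $\sY$ that is the identity on $X$. Over every flow box of $\sY$, the map $F$ is a product.
\end{proposition}

\begin{proof}
The notion of morphism to $\sY$ makes sense over any open subset of $\sY$, for maps that are proper over that subset. Let $W=V\times T'$ be a flow box for a frame $e$, and let $F$ be a morphism over $W$. By properness the flow of $Z_{F^*e}$ exists as long as that of $Z_e$ does, and it identifies $F^{-1}(W)$ with $F^{-1}(V)\times T'$. Conversely, such a product is a morphism over $W$, with $Z_{uF^*e}=\de/\de t+H_{\log u}$. So for every $\tau\in T'$, restriction to the slice $t=\tau$ is an equivalence between morphisms over $W$ and proper Poisson maps to the slice.

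Fix $t_1\in T$. Cover the compact space $Y_{t_1}$ by very small sets, and take a sufficiently small disc $T'$ around $t_1$. We obtain finitely many triples of flow boxes $W_i\subset W_i'\subset W_i''$ over $T'$ such that the $W_i$ cover $\sY|_{T'}$, and
\[W_j\subset W_i',\qquad W_j'\subset W_i''\qquad\text{whenever }W_i\cap W_j\ne\emptyset.\]
Given $\tau\in T'$ and a proper Poisson map to $Y_{\tau}$, let $\sX_i$ be its extension over $W_i''$. If $W_i\cap W_j\neq\emptyset$, there is a unique isomorphism $\sX_i\cong\sX_j$ over $W_j'$ that is the identity for $t=\tau$. If $W_i\cap W_j\cap W_k\ne\emptyset$, the three relevant isomorphisms are defined over the flow box $W_k$. They satisfy the cocycle condition there, because they do on the slice. Hence the spaces $\sX_i|_{W_i}$ glue.

We have shown that every point of $T$ lies in a disc $T'$ over which restriction to any fibre is an equivalence. We conclude by continuation along paths, since $T$ is simply connected.
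\end{proof}

Every germ of $F_t$ over a point of $Y_t$ is isomorphic to a germ of $f$. Therefore $F$ inherits from $f$ the properties of being a closed embedding, of being a small contraction, and of having $K$ or $-K$ relatively ample.

\begin{definition}
A \emph{Poisson boundary} on a normal projective Poisson variety $X$ is an effective $\Q$-divisor $\Delta$, whose components are Poisson subvarieties, such that $(X,\Delta)$ is log canonical and $K_X+\Delta\sim_{\Q}0$.
\end{definition}

\begin{lemma}\label{lem.boundary}
Let $(\sX,\sL)$ be a Hitchin family, projective locally over $T$. Every Poisson boundary on $X_0$ extends to a $\Q$-divisor $\Delta$ on $\sX$ such that $(\sX,\Delta+X_t)$ is log canonical for every $t$, and $K_{\sX}+\Delta\sim_{\Q}0$ locally over $T$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop.transport} to the inclusion of each component. In flow boxes $(\sX,\Delta)$ is the product of a log canonical pair with a disc. This gives the first assertion, and shows that some multiple $N$ of $K_{\sX}+\Delta$ is a line bundle.

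Intersection numbers are locally constant in $t$, so $N$ is numerically trivial on every fibre. A numerically trivial log canonical divisor of a projective log canonical pair is torsion \cite{gongyo}. By semicontinuity and Baire's theorem, a fixed multiple of $N$ has a section on every fibre. It is then trivial on every fibre, and so is pulled back from $T$.
\end{proof}

\bigskip
\section{A finite generation criterion}

We use the following analytic version of \cite{BCHM}, due to Fujino \cite[Theorem 1.18]{fujino}. If $p\colon\sX\to T$ is projective and $(\sX,\Gamma)$ is a klt pair with rational coefficients, then $R(K_{\sX}+\Gamma)$ is a locally finitely generated $\Oh_T$-algebra. The next statement is in the spirit of \cite{HX}. Its point is that, thanks to the boundary, a hypothesis on a single fibre is enough.

\begin{theorem}\label{thm.fg}
Let $(\sX,\sL)$ be a Hitchin family, projective locally over $T$, such that $X_0$ is klt and has a Poisson boundary. Assume that $K_{\sX}+\Gamma\sim_{\Q}c\sL$, where $c>0$ is rational, $\Gamma$ is effective, and $(\sX,\Gamma)$ is klt near some fibre. Then $R(\sL)$ is locally finitely generated.
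\end{theorem}

\begin{proof}
The non-klt locus of $(\sX,\Gamma)$ is closed analytic, so its image in $T$ is discrete. Fix $t_0\in T$ and work over a small disc around $t_0$, over which this locus is contained in $X_{t_0}$. Let $\Delta$ be as in Lemma~\ref{lem.boundary}. Take a log resolution of $(\sX,\Delta+\Gamma+X_{t_0})$, and let $E$ be one of the finitely many exceptional divisors or strict transforms on it. Write $a(E,-)$ for its log discrepancy.

If $E$ does not lie over $t_0$, then $a(E,\Delta)\ge0$ and $a(E,\Gamma)>0$. If $E$ lies over $t_0$, then
\[a(E,\Delta)\ge\operatorname{ord}_E(t-t_0)>0,\]
because $(\sX,\Delta+X_{t_0})$ is log canonical. Hence $\Gamma_\lambda=(1-\lambda)\Delta+\lambda\Gamma$ is a klt boundary for small rational $\lambda>0$. Since $K_{\sX}+\Gamma_\lambda\sim_{\Q}\lambda c\sL$, Fujino's theorem applies.
\end{proof}

\begin{corollary}\label{cor.small}
Let $(\sX,\sL)$ be a Hitchin family, projective locally over $T$, such that $X_0$ is klt and has a Poisson boundary. Let $g\colon X_0\to Y$ be a small contraction onto a variety of klt type, and assume $L_0=g^*A$ with $A$ ample. Then $\Projan R(\sL)$ is a polarized Hitchin family over $T$ with central fibre $(Y,A)$.
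\end{corollary}

\begin{proof}
Both $X_0$ and $Y$ have rational singularities, so $H^1(X_0,mL_0)=H^1(Y,mA)=0$ for all large divisible $m$. Thus all sections of $mL_0$ extend to nearby fibres, and $\sL$ is semiample over a disc $T'$ around $0$. By Lemma~\ref{lem.proj} it defines a morphism $G\colon\sX|_{T'}\to\sY'$ onto a polarized Hitchin family $(\sY',\sA)$, with central fibre $g$. In particular $G$ is small. It suffices to verify the hypothesis of Theorem~\ref{thm.fg}.

Let $(Y,B)$ be klt, let $m\ge2$ be sufficiently divisible, and let $c\gg0$ be an integer. For a general $H\in|mcA-m(K_Y+B)|$, the divisor $\Gamma_Y=B+H/m$ is a klt boundary. Moreover $m\Gamma_Y$ is the zero divisor of a section of the reflexive sheaf $\Oh_Y(mcA-mK_Y)$.

Flow boxes show that $\Oh_{\sY'}(-mK_{\sY'})$ is flat over $T'$ and restricts to $\Oh_Y(-mK_Y)$. By Serre vanishing, our section therefore extends to a neighbourhood of $Y$ in $\sY'$. As $G$ is small, we get a section of $mc\sL-mK_{\sX}$ near $X_0$. By Cartan's Theorem A on $T$, some global section has the same restriction to $X_0$; let $m\Gamma$ be its divisor. The pair $(X_0,\Gamma|_{X_0})$ is crepant to $(Y,\Gamma_Y)$, hence klt. By inversion of adjunction, $(\sX,\Gamma)$ is klt near $X_0$.
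\end{proof}

\bigskip
\section{Completeness of Hitchin deformations}

\begin{definition}
A normal projective Poisson variety $(Y,\pi)$ is \emph{admissible} if it is of klt type, it has a Poisson boundary, and $\langle\pi,\alpha\rangle=0$ for every holomorphic $2$-form $\alpha$ on $Y_{\reg}$.
\end{definition}

A small projective modification of an admissible variety is admissible: take strict transforms of the boundaries.

\begin{lemma}\label{lem.base}
Let $X$ be admissible and klt, and let $f\colon X\to Y$ be a contraction such that $-K_X$ is $f$-ample. Then $Y$ is admissible.
\end{lemma}

\begin{proof}
A general relatively anticanonical $\Q$-divisor $\Gamma$ gives a klt pair with $K_X+\Gamma$ pulled back from $Y$. So $Y$ is of klt type by \cite[Theorem 0.2]{ambro}. A holomorphic $2$-form $\alpha$ on $Y_{\reg}$ then extends to a resolution of $Y$ \cite[Theorem 1.4]{GKKP}. Hence it pulls back to a holomorphic form on $X_{\reg}$, and $f^*\langle\pi_Y,\alpha\rangle=\langle\pi_X,f^*\alpha\rangle=0$.

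Let $\Delta$ be a Poisson boundary on $X$. If $f$ is birational, then $f_*\Delta$ is a Poisson boundary on $Y$. Otherwise we use the canonical bundle formula for $(X,\Delta)\to Y$, see \cite{kollar,BFMT}. It gives a resolution $\hat Y\to Y$ and $\Q$-divisors $\hat B,\hat M$ with $K_{\hat Y}+\hat B+\hat M\sim_{\Q}0$ and the following properties.
\begin{enumerate}
\item The pair $(\hat Y,\hat B)$ is sub log canonical. The push-forward $B$ of $\hat B$ to $Y$ is effective. Its coefficient along a prime divisor $E$ is $1$ minus the log canonical threshold of $f^*E$, with respect to $(X,\Delta)$, over the generic point of $E$.
\item On an alteration of $\hat Y$, the divisor $\hat M$ is the Schmid extension of the deepest Hodge piece of a polarizable integral variation of Hodge structure. This variation is a pure piece of the cohomology of a cyclic cover of a log resolution of the general fibres.
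\item $\hat M$ is semiample \cite[Theorem 1.5]{BFMT}.
\end{enumerate}
For a general $G\in|m\hat M|$, with $m$ large and divisible and with push-forward $G_Y$, the pair $(Y,B+G_Y/m)$ is log canonical and $K_Y+B+G_Y/m\sim_{\Q}0$. We have to show that the components of $B$ and $G_Y$ are Poisson.

Let $g$ be a local function on $Y$. The flow of $H_g$ lifts to the flow of $H_{f^*g}$, which preserves $\Delta$. If $H_g$ is transverse to a prime divisor $E$ at a general point, then near that point $(X,\Delta)\to Y$ is a product in a direction transverse to $E$. The threshold in (1) is then $1$, so $E$ is not a component of $B$.

At a general point of $Y$ the flow trivializes the family of pairs along the orbits of $H_g$. It also trivializes their functorial log resolutions and the cyclic covers in (2). So $H_g$ is tangent to the fibres of the period map. These fibres are algebraic \cite[Theorem 1.1]{BBT}, and the Schmid extension has degree zero on the closure of any curve contained in one of them. Hence the morphism defined by $|m\hat M|$ is constant along the orbits of $H_g$. In other words, ratios of sections of $m\hat M$ are rational Casimirs. The components of $G_Y$ are components of the divisor of such a ratio, and therefore are Poisson.
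\end{proof}

\begin{lemma}\label{lem.CY}
If $X$ is admissible and klt, and $K_X\equiv0$, then $\pi=0$.
\end{lemma}

\begin{proof}
By the Bochner principle \cite[Theorem A]{GGK}, every holomorphic tensor on $X_{\reg}$ is parallel for a Ricci-flat K\"ahler metric. Lowering the indices of $\overline{\pi}$ gives a parallel, hence holomorphic, $(2,0)$-form $\alpha$. The pairing $\langle\pi,\alpha\rangle$ is a nonzero multiple of $|\pi|^2$.
\end{proof}

Let now $Y$ be admissible and let $A$ be an ample $\Q$-line bundle on it. As $Y$ is of klt type, \cite{BCHM} provides the small modification
\[g\colon X=\Proj\bigoplus_{m\ge0}\Oh_Y(mK_Y)\to Y,\]
where $X$ is klt and $K_X$ is $g$-ample. Thus $g^*A+sK_X$ is ample for small $s>0$.

Assume $\pi\neq0$. By Lemma~\ref{lem.CY} the Poisson boundary of $X$ is nonzero, so $K_X$ is not pseudoeffective. Let $s$ be the largest number such that $g^*A+sK_X$ is nef. By the rationality and base point free theorems, $s$ is rational and there is a contraction $f$ with
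\begin{equation}\label{equ.step}
Y\xleftarrow{\;g\;}X\xrightarrow{\;f\;}Y',\qquad g^*A+sK_X=f^*A',\qquad A'\text{ ample}.
\end{equation}
The divisor $-K_X$ is $f$-ample, so $Y'$ is admissible by Lemma~\ref{lem.base}. If $H^1(Y,\Oh_Y)=0$, then $H^1(X,\Oh_X)=0$ because the singularities are rational, and so $H^1(Y',\Oh_{Y'})=0$ by the Leray spectral sequence. We call $(Y',A')$ the \emph{reduction} of $(Y,A)$.

\begin{lemma}\label{lem.termination}
After finitely many reductions the Poisson structure is zero.
\end{lemma}

\begin{proof}
It is enough to exclude an infinite sequence of birational reductions. Such a sequence is a minimal model program with scaling, in the form in which whole extremal faces are contracted, as in \cite{ST}. Let $X=X_0,X_1,\ldots$ be its middle terms and $s_0,s_1,\ldots$ its thresholds. Then $X_i$ is the ample model of $g^*A+sK_X$ for
\[s_0+\cdots+s_{i-1}<s<s_0+\cdots+s_i.\]
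These values of $s$ are bounded, as $K_X$ is not pseudoeffective. For fixed small $\epsilon>0$, the divisor $g^*A+sK_X$ is proportional to $K_X+(s-\epsilon)^{-1}(g^*A+\epsilon K_X)$, where $g^*A+\epsilon K_X$ is ample. So only finitely many ample models occur \cite[Corollary 1.1.5]{BCHM}. On the other hand they are pairwise distinct, since the transform of $g^*A+sK_X$ is not nef on $X_i$ for $s>s_0+\cdots+s_i$.
\end{proof}

\begin{theorem}\label{thm.complete}
Let $Y$ be an admissible Poisson variety and $A$ an ample $\Q$-line bundle on $Y$.
\begin{enumerate}
\item There is a polarized Hitchin family over $\C$ with central fibre $(Y,A)$.
\item If $H^1(Y,\Oh_Y)=0$, any two polarized Hitchin families over $T$ with central fibre $(Y,A)$ are isomorphic, by an isomorphism that is the identity on $Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on the number of reductions in Lemma~\ref{lem.termination}. If $\pi=0$, take $Y\times\C$ with $Z_e=\de/\de t$. In any Hitchin family with this central fibre the bracket is zero, so $Z_e$ is a global vector field and trivializes the family. When $H^1(Y,\Oh_Y)=0$ the polarization is then pulled back from $Y$, and (2) follows. Assume now $\pi\ne0$ and consider \eqref{equ.step}.

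(1) By induction $(Y',A')$ is the central fibre of a polarized Hitchin family $(\sY',\sA')$ over $\C$. Let $F\colon\sX\to\sY'$ be the transport of $f$. The divisor $-K_{\sX}$ is $F$-ample, so $\sX$ is projective locally over $\C$. By Example~\ref{ex.canonical}, the Poisson $\Q$-line bundle
\[\sL=F^*\sA'-sK_{\sX}\]
again satisfies $Z_e(t)=1$. Hence $(\sX,\sL)$ is a Hitchin family, with central fibre $(X,g^*A)$. By Corollary~\ref{cor.small}, $\Projan R(\sL)$ is the required family.

(2) Let $(\sY,\sA)$ be any polarized Hitchin family over $T$ with central fibre $(Y,A)$, and let $G\colon\sX\to\sY$ be the transport of $g$. Every fibre $X_t$ is klt, $K_{X_t}$ is $G$-ample, and $K_{X_t}$ is not nef by Lemma~\ref{lem.boundary}. Let $s(t)$ be the largest number such that $G^*\sA+s(t)K_{\sX}$ is nef on $X_t$. We claim that $s(t)$ is locally constant.

Fix $t_1$ and put $\sN=G^*\sA+s(t_1)K_{\sX}$, so that $(\sX,\sN)$ is a Hitchin family. On $X_{t_1}$ the bundle $\sN$ is semiample and contracts some $K$-negative curve. Its large multiples have no higher cohomology there, by Kawamata-Viehweg vanishing. So $\sN$ is semiample over a neighbourhood of $t_1$, where it defines a morphism of Hitchin families extending the contraction of $X_{t_1}$. This morphism is a product over flow boxes. Hence on nearby fibres $\sN$ is nef and is trivial on some $K$-negative curve, which proves the claim.

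Thus $s(t)=s$ on $T$, and $G^*\sA+sK_{\sX}$ defines a morphism $F\colon\sX\to\sY'$ onto a polarized Hitchin family, with central fibre $f$. By induction $(\sY',\sA')$ is determined by $(Y',A')$. Then $\sX$ is determined by Proposition~\ref{prop.transport}. So are the Poisson bundle $G^*\sA=F^*\sA'-sK_{\sX}$ and the Hitchin family $\sY=\Projan R(G^*\sA)$.
\end{proof}

\begin{remark}
For smooth $Y$ of dimension $d$, the condition on $2$-forms is necessary. Let $\omega\in c_1(A)$. The obstruction to deforming $A$ in the direction $\pi^{\#}(\omega)$ is a nonzero multiple of $[\iota_\pi\omega^2]\in H^2(Y,\Oh_Y)$. For a holomorphic $2$-form $\alpha$, the integral of $\iota_\pi\omega^2\wedge\alpha\wedge\omega^{d-2}$ is a nonzero multiple of the constant $\langle\pi,\alpha\rangle$. The same formula shows that the condition holds if $h^{2,0}(Y)=0$ or if $\pi$ has a zero.
\end{remark}

\bigskip
\section{An application to periods of log symplectic manifolds}

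A Poisson manifold $(X,\pi)$ of dimension $2n$ is \emph{log symplectic} if $\pi^n$ vanishes along a reduced divisor $D$. We put $U=X\setminus D$ and denote by $\sigma$ the symplectic form inverse to $\pi$ on $U$. Throughout this section we assume that
\begin{equation}\label{equ.standing}
X\text{ is projective},\qquad(X,D)\text{ is log canonical},\qquad H^1(X,\Oh_X)=H^2(X,\Oh_X)=0.
\end{equation}
Then $D$ is a Poisson boundary and $X$ is admissible. Let $W\subset H^2(U,\C)$ be the image of $H^2(X,\C)$; it is spanned by ample classes. We call $[\sigma]\in H^2(U,\C)$ the \emph{period}, and its class modulo $W$ the \emph{residue}.

\begin{example}
Let $S$ be a rational surface with a Poisson structure vanishing on a smooth or nodal curve $E$. The Hilbert scheme $S^{[n]}$ is log symplectic \cite{bottacin} and satisfies \eqref{equ.standing}. Indeed the product $(S,E)^n$ is log canonical, the map from $S^n$ to the symmetric product is \'etale in codimension one, and the Hilbert-Chow morphism is crepant.
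\end{example}

By a \emph{locally trivial family} we mean a smooth, locally projective family $\sX\to B$ of such Poisson manifolds, over a connected manifold, which is a product of Poisson families locally on $\sX$. The spaces $H^2(X_b)$ and $H^2(U_b)$ then form local systems. So it makes sense to differentiate the period, and to ask that the residue be constant.

We first need the local theory. For normal crossing divisors it is known, in a much more general form \cite{ran,MPS}; we include the short proof of what we use.

\begin{lemma}\label{lem.KS}
Let $\sX\to B$ be a locally trivial family over a polydisc.
\begin{enumerate}
\item If the period does not depend on one of the coordinates, then the family is trivial in that direction.
\item If $B=T$ is a disc, the family is a Hitchin family for an extension of a given $\Q$-line bundle $L$ on $X_0$ if and only if its period is $[\sigma_0]+t\,c_1(L)$.
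\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sP$ be the sheaf of vertical Poisson vector fields and $j\colon\sU\to\sX$ the complement of the polar divisor. At smooth points of this divisor, $\sigma$ is a nondegenerate logarithmic form and Poisson vector fields are logarithmic. So contraction with $\sigma$ identifies $\sP$ with the sheaf of relative forms
\[dg+\sum a_k\,d\log f_k,\qquad g\in\Oh_{\sX},\quad a_k\in\Oh_B,\]
where the $f_k$ define the local branches of the divisor. To see this, subtract the residues, which are constant on each branch of each fibre, and use Hartogs' theorem. Conversely $H_{\log f_k}$ is holomorphic, since each branch is Poisson.

The forms $d\log f_k$ are a local basis of $R^1j_*\C$. Hence the map from the complex $[\Oh_{\sX}\to\sP]$ to $j_*\Omega^{\bullet}_{\sU/B}$ is an isomorphism on the cohomology sheaves of degrees $0$ and $1$. It is therefore injective on second hypercohomology. As $H^1(\sX,\Oh_{\sX})=0$, we obtain an injection
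\[H^1(\sX,\sP)\hookrightarrow H^2(U_0,\C)\otimes\Oh(B).\]
By the \v{C}ech description of the Gauss-Manin connection, it takes the Kodaira-Spencer class of a vector field on $B$ to the corresponding derivative of the period. It takes the cocycle \eqref{equ.KS} to $c_1(L)$, once we fix the sign of $\sigma$ suitably. Both assertions follow, since line bundles extend to $\sX$ when $H^2(X_0,\Oh_{X_0})=0$.
\end{proof}

\begin{lemma}\label{lem.chart}
There is a locally trivial family over a neighbourhood of $0$ in $W$, with central fibre $X$ and period $[\sigma]+\xi$ at the point $\xi$. In any locally trivial deformation of $X$ with constant residue, each nearby fibre is isomorphic, compatibly with parallel transport, to the member of this family with the same period.
\end{lemma}

\begin{proof}
Embed $X$ by a very ample bundle $\Oh(1)$ without higher cohomology. Let $S$ be a small Stein neighbourhood of the corresponding point $x$ in the scheme, possibly not reduced, of projective subvarieties equipped with a Poisson structure. Choose line bundles $M_1,\ldots,M_r$ whose classes form a basis of $W$, and extend them to the universal family.

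For each $M_k$, the cocycle $H_{\log g_{ij}}$ defines a first order deformation of the universal Poisson family. The bundle $\Oh(1)$ and its sections extend to it, so it is induced by a vector field $\Theta_k$ on $S$. By construction $\Theta_k$ has local Poisson lifts to the universal family, with differences $H_{\log g_{ij}}$. For small $\xi=\sum\xi_kc_1(M_k)$ put
\[\psi_\xi=\exp(\xi_r\Theta_r)\circ\cdots\circ\exp(\xi_1\Theta_1).\]
If $\gamma\colon B\to S$ induces a locally trivial family, the flows of these lifts show that $(b,\xi)\mapsto\psi_\xi^{\pm1}(\gamma(b))$ does too. By Lemma~\ref{lem.KS} its period is that of $\gamma(b)$ plus $\pm\xi$. In particular $\xi\mapsto\psi_\xi(x)$ is the required family.

A deformation with constant residue is locally induced by some $\gamma$ with $\gamma(0)=x$, and has period $[\sigma]+\xi(b)$ with $\xi(b)\in W$. The family
\[(b,\eta)\mapsto\psi_\eta\bigl(\psi_{\xi(b)}^{-1}(\gamma(b))\bigr)\]
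has period $[\sigma]+\eta$, so it is trivial in the directions of $b$. For $\eta=\xi(b)$ this identifies the fibre $\gamma(b)$ with the fibre $\psi_{\xi(b)}(x)$.
\end{proof}

Fix $X$. Consider the manifolds $X'$ that can be reached from $X$ by a finite chain of locally trivial families with constant residue. \emph{Mark} them by the isomorphisms $H^2(X',\Q)\cong H^2(X,\Q)$ and $H^2(U',\C)\cong H^2(U,\C)$ given by parallel transport along a path in the chain. Let $\sM$ be the set of isomorphism classes of these marked Poisson manifolds, and define
\[P\colon\sM\to W,\qquad P(X')=[\sigma']-[\sigma].\]
The families of Lemma~\ref{lem.chart} give local sections of $P$, which we call \emph{charts}. Two charts that agree at a point agree near it. So $\sM$ is a connected complex manifold, in general not Hausdorff, and $P$ is a local isomorphism. For a rational class $L$ let $\sM_L\subset\sM$ be the open set on which $L$ is ample. We also write $L$ for the image of $c_1(L)$ in $W$.

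\begin{theorem}\label{thm.torelli}
Let $X$ be a log symplectic manifold satisfying \eqref{equ.standing}.
\begin{enumerate}
\item The period map $P\colon\sM\to W$ is surjective.
\item Its restriction to each $\sM_L$ is injective, and its fibre over a very general point of $W$ is a single point.
\item Any two manifolds with the same period are related by a birational map preserving the symplectic forms.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $r=\dim W>0$, since otherwise $\sM$ is a point. In a projective family, the locus where a line bundle is not ample is closed analytic. As $\sM$ is connected, a nonempty $\sM_L$ is the complement of a nowhere dense closed analytic subset.

For $y\in\sM_L$, let $\phi_L^t(y)\in\sM_L$ be the fibre at $t\in\C$ of the family given by Theorem~\ref{thm.complete}. The uniqueness in that theorem shows that $\phi_L$ is an action of $\C$ on $\sM_L$. Together with Lemma~\ref{lem.KS}, it also gives
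\begin{equation}\label{equ.flow}
P(\phi^t_L(y))=P(y)+tL,\qquad\phi_L^t(c(\xi))=c(\xi+tL),
\end{equation}
where $c$ is any chart with values in $\sM_L$ and with convex domain containing $\xi$ and $\xi+tL$. In particular the action is continuous. We now use these orbits in the way twistor lines are used in \cite{verbitsky,huybrechts}.

\emph{Step 1: $\sM_L$ is Hausdorff.} Let $y,y'\in\sM_L$ be inseparable; they have the same period. Choose a basis of $W$ consisting of classes close to $L$, hence ample on both. Let $c,c'$ be charts at $y,y'$, defined on the same polydisc for this basis, on which all the classes of the basis are ample. The charts agree at some point. By \eqref{equ.flow} the set where they agree is invariant under translation along each coordinate. Hence $c=c'$ and $y=y'$.

\emph{Step 2: a generic section.} Choose ample classes $L_1,\ldots,L_r$ on $X$ that form a basis of $W$, and use them to identify $W$ with $\C^r$. The open set $\sM'=\bigcap\sM_{L_k}$ is dense, connected and Hausdorff. We construct open sets $\Omega_k\subset\C^k$ and continuous sections $\rho\colon\Omega_k\to\sM'$ of $P$, starting with $\Omega_0=\{0\}$ and $\rho(0)=X$. The map
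\[\Omega_{k-1}\times\C\to\sM,\qquad(\xi,t)\mapsto\phi_{L_k}^t(\rho(\xi))\]
is a continuous, hence holomorphic, section of $P$. Let $\Omega_k$ be the inverse image of $\sM'$, and let $\rho$ be the restriction to it. The complement of $\Omega_k$ in $\Omega_{k-1}\times\C$ is closed analytic and misses $\Omega_{k-1}\times\{0\}$.

By induction on $k$, the set $\Omega_k$ is connected and meets every polydisc of $\C^k$ in a connected dense subset. It also meets every translate of $\R^k$ in a dense subset, because a nowhere dense analytic set contains no open piece of such a translate. Put $\Omega=\Omega_r$.

\emph{Step 3: proof of (1).} Let $\eta\in W$. As $\Omega$ is open and meets $\eta+\R^r$ in a dense subset, there are positive rational numbers $a_k$ such that $L=\sum a_kL_k$ satisfies $\eta-L\in\Omega$. The class $L$ is ample on $\rho(\eta-L)$, and $\phi^1_L(\rho(\eta-L))$ has period $\eta$.

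\emph{Step 4: proof of (2).} Let $y\in\sM'$ lie in the closure of $\rho(\Omega)$, and let $c\colon B\to\sM'$ be a chart at $y$ defined on a polydisc. The sections $c$ and $\rho$ agree at some point. They agree on all of $B\cap\Omega$, since this set is connected and $\sM'$ is Hausdorff. So the closure of $\rho(\Omega)$ in $\sM'$ is open, and therefore equals $\sM'$.

It follows that every chart of $\sM$ agrees with $\rho$ on a dense open subset of its domain. Consequently any two points with the same period are inseparable. By Step 1, $P$ is injective on $\sM_L$.

Remove from $\Omega$ the countably many nowhere dense analytic sets $\rho^{-1}(\sM\setminus\sM_L)$, for the classes $L$ with $\sM_L\neq\emptyset$. If $\xi$ is one of the remaining points and $P(y)=\xi$, then an ample class of $y$ is ample on $\rho(\xi)$. Hence $y=\rho(\xi)$.

\emph{Step 5: proof of (3).} Let $P(y)=P(y')=\eta$, and let $c'$ be a chart at $y'$. Choose a basis of $W$ consisting of classes that are ample on $y$. In the chart $c'$, they are all ample outside a nowhere dense analytic set. Choose a positive rational combination $L$ of them such that the line $\eta+\C L$ is not contained in this set near $\eta$.

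By Lemma~\ref{lem.KS}, the restriction of the chart to this line is a Hitchin family $(\sX',\sL)$ over a small disc $T$, and $\sL$ is ample on $X'_t$ for $t\ne0$. By (2) we have $c'(\eta+tL)=\phi^t_L(y)$ for $t\neq0$.

Fix $t_1\neq0$. For $a\gg0$, the bundle $a\sL-K_{\sX'}$ is ample on $X'_{t_1}$. A general section of a large multiple of it on this fibre extends to $\sX'$, and gives a divisor $\Gamma$ as in Theorem~\ref{thm.fg}. So $\sY=\Projan R(\sL)$ is a polarized Hitchin family, and $\Phi\colon\sX'\dashrightarrow\sY$ is an isomorphism over $T\setminus\{0\}$. By Theorem~\ref{thm.complete}(2), applied with base point $t_1$, the fibre $Y_0$ is the manifold $y$.

Dividing a nonzero section of some $m\sL$ by a power of $t$, we find a section $v$ that does not vanish identically on $X_0'$. On the set $\{v\ne0\}$ the map $\Phi$ is holomorphic and Poisson, and it commutes with the flows of $Z_v$. It is injective on $X'_0\cap\{v\neq0\}$: two points with the same image would flow to two points of a nearby fibre with the same image. So $\Phi$ induces a birational Poisson map $X_0'\dashrightarrow Y_0$.
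\end{proof}

When the components of $D$ carry no holomorphic $1$-forms, every deformation of the pair is of the above kind, and we obtain a statement in terms of Hodge structures.

\begin{corollary}\label{cor.pairs}
Let $X$ be a log symplectic manifold satisfying \eqref{equ.standing}. Assume that $D$ has simple normal crossings and that $H^1(D_k,\Oh_{D_k})=0$ for each component $D_k$. Let $(X',D')$ be a deformation of $(X,D)$ through projective simple normal crossing pairs, and let $\mu$ denote parallel transport along a path.

If $\mu\colon H^2(U')\to H^2(U)$ is an isomorphism of mixed Hodge structures, then the two pairs are crepant birational. If moreover $\mu\colon H^2(X')\to H^2(X)$ takes some ample class to an ample class, then $\mu$ is induced by an isomorphism of pairs.
\end{corollary}

\begin{proof}
For every pair $(X_b,D_b)$ of the family, $H^2(U_b)$ is an extension of a Hodge structure of type $(2,2)$ by $W$, which is of type $(1,1)$. Hence
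\[H^2(U_b,\C)=F^2\oplus W,\qquad F^2=H^0(X_b,\Omega^2_{X_b}(\log D_b)).\]
On the universal cover of the base there is therefore a unique holomorphic family of closed logarithmic forms $\sigma_b$ with the same residue as $\sigma$.

The section $\sigma_b^n$ of the numerically trivial bundle $K_{X_b}+D_b$ is either zero or nowhere vanishing. Its class lies in $F^{2n}$ of the substructure of $H^{2n}(U_b)$ spanned by products of classes of degree two. This substructure is of Hodge-Tate type, so $\sigma_b^n$ is nonzero if and only if its image in the weight $4n$ quotient is nonzero. That image depends only on the residue. Thus every $\sigma_b$ is log symplectic.

Trivialize the family of pairs near a point of the total space. The derivative of $\sigma_b$ along a coordinate vector field $\de$ has its class in $W$, and so is locally exact. By the logarithmic Poincar\'e lemma it equals $d\beta$ for a relative logarithmic $1$-form $\beta$. If $\zeta$ is the logarithmic vector field with $\iota_\zeta\sigma_b=\beta$, then $\de-\zeta$ preserves the symplectic forms. So the family is locally trivial with constant residue.

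Finally, if $\mu$ preserves $F^2$, then $\mu[\sigma']=[\sigma]$, and Theorem~\ref{thm.torelli} applies. A birational map preserving the symplectic forms preserves the volume forms $\sigma^n$, and is therefore crepant.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ambro} F. Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. 141 (2005), 385--403.

\bibitem{BBT} B. Bakker, Y. Brunebarbe, J. Tsimerman, \emph{o-minimal GAGA and a conjecture of Griffiths}, Invent. Math. 232 (2023), 163--228.

\bibitem{BFMT} B. Bakker, S. Filipazzi, M. Mauri, J. Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture}, arXiv:2508.19215.

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem{bottacin} F. Bottacin, \emph{Poisson structures on Hilbert schemes of points of a surface and integrable systems}, Manuscripta Math. 97 (1998), 517--527.

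\bibitem{FM} D. Fiorenza, M. Manetti, \emph{Formality of Koszul brackets and deformations of holomorphic Poisson manifolds}, Homology Homotopy Appl. 14 (2012), 63--75.

\bibitem{friedman} R. Friedman, \emph{On the geometry of anticanonical pairs}, arXiv:1502.02560.

\bibitem{fujino} O. Fujino, \emph{Minimal model program for projective morphisms between complex analytic spaces}, arXiv:2201.11315.

\bibitem{gongyo} Y. Gongyo, \emph{Abundance theorem for numerically trivial log canonical divisors of semi-log canonical pairs}, J. Algebraic Geom. 22 (2013), 549--564.

\bibitem{GGK} D. Greb, H. Guenancia, S. Kebekus, \emph{Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups}, Geom. Topol. 23 (2019), 2051--2124.

\bibitem{GKKP} D. Greb, S. Kebekus, S. Kov\'acs, T. Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011), 87--169.

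\bibitem{GHK} M. Gross, P. Hacking, S. Keel, \emph{Moduli of surfaces with an anti-canonical cycle}, Compos. Math. 151 (2015), 265--291.

\bibitem{gualtieri} M. Gualtieri, \emph{Generalized K\"ahler metrics from Hamiltonian deformations}, arXiv:1807.09704.

\bibitem{HX} C. Hacon, C. Xu, \emph{Existence of log canonical closures}, Invent. Math. 192 (2013), 161--195.

\bibitem{hitchin} N. Hitchin, \emph{Deformations of holomorphic Poisson manifolds}, Mosc. Math. J. 12 (2012), 567--591.

\bibitem{huybrechts} D. Huybrechts, \emph{A global Torelli theorem for hyperk\"ahler manifolds (after M. Verbitsky)}, Ast\'erisque 348 (2012), 375--403.

\bibitem{kaledin} D. Kaledin, \emph{On the coordinate ring of a projective Poisson scheme}, arXiv:math/0312134.

\bibitem{kollar} J. Koll\'ar, \emph{Kodaira's canonical bundle formula and adjunction}, in: Flips for 3-folds and 4-folds, Oxford Univ. Press (2007), 134--162.

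\bibitem{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press (1998).

\bibitem{looijenga} E. Looijenga, \emph{Rational surfaces with an anti-canonical cycle}, Ann. of Math. 114 (1981), 267--322.

\bibitem{lutz} W. Lutz, \emph{A generic Torelli theorem for certain log Calabi--Yau threefolds}, arXiv:2412.06925.

\bibitem{MPS} M. Matviichuk, B. Pym, T. Schedler, \emph{A local Torelli theorem for log symplectic manifolds}, arXiv:2010.08692.

\bibitem{namikawa} Y. Namikawa, \emph{Flops and Poisson deformations of symplectic varieties}, Publ. RIMS 44 (2008), 259--314.

\bibitem{polishchuk} A. Polishchuk, \emph{Algebraic geometry of Poisson brackets}, J. Math. Sci. 84 (1997), 1413--1444.

\bibitem{ran} Z. Ran, \emph{Deformations of holomorphic pseudo-symplectic Poisson manifolds}, Adv. Math. 304 (2017), 1156--1175.

\bibitem{ST} J. Song, G. Tian, \emph{The K\"ahler--Ricci flow through singularities}, Invent. Math. 207 (2017), 519--595.

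\bibitem{verbitsky} M. Verbitsky, \emph{Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. 162 (2013), 2929--2986.

\end{thebibliography}

\end{document}
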